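# Gaussian waves on deterministic expanders with random signs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge 3$ and let $G$ be an arbitrary $d$-regular expander with few short cycles. Put independent random signs on its edges, each sign having probability at least some fixed $p>0$. We show that, with exponentially high probability, every almost eigenvector in the bulk of the spectrum is locally close to a Gaussian wave of variance at most $1$. Without expansion the same holds, away from the eigenvalue $0$, with a random variance. We also obtain joint Gaussianity at arbitrary bulk eigenvalues, and independence from any prescribed function on $G$. The main tool is a theorem that needs no randomness in the graph or in the signs: a random almost eigenvector is locally distributed as its posterior mean under a noisy observation, plus an independent Gaussian wave.

## 1. Introduction

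Berry's conjecture [Be] predicts that the eigenfunctions of a chaotic system look locally like Gaussian waves. A formulation for Benjamini–Schramm convergent sequences is given in [ABL]. For sparse graphs, the basic result is due to Backhausz and Szegedy [BS]. They proved that every almost eigenvector of a random $d$-regular graph with entry sum $0$ is close to a Gaussian wave with variance in $[0,1]$. Dembo and McKenzie [DM] extended their approach to configuration models of finite cone type. For proper eigenvectors of random regular graphs the variance is now known to be $1$, by He, Huang and Yau [HHY] at the spectral edge and by He, Huang and Wang [HHW] in the bulk.

In all these theorems the graph itself is random. Berry's prediction, however, is about a given geometry. For a given expander of large girth, Anantharaman and Le Masson [AL] proved quantum ergodicity, which controls quadratic statistics of most eigenvectors. Gaussianity of all eigenvectors is false at this level of generality. An eigenvector of $K_{d+1}$ with two values pulls back to every cover of $K_{d+1}$, and these covers include expanders with few short cycles [Bo]; the example is noted in [DM].

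We show that such exceptions are destroyed by an arbitrarily small density of random signs. The graph may be any expander with few short cycles, for instance a non-bipartite Lubotzky–Phillips–Sarnak graph [LPS]. Signings are the 2-lift model of Bilu and Linial [BL]. Their extreme eigenvalues have been studied intensively [BL, MSS, MOP], but we know of no earlier Gaussianity theorem for their eigenvectors.

The method of [BS] does not reach this model. It rests on an entropy inequality obtained by counting graphs, and a fixed graph can violate that inequality. Moreover, a signing carries at most $d/2$ bits per vertex, whereas the counting argument is applied to arbitrarily fine discretizations.

Our argument has three parts.

1. Observe a random almost eigenvector through Gaussian noise in a narrow spectral window. On any graph with few short cycles, the part that cannot be recovered is locally an independent Gaussian wave (Theorem 4).
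2. Resample a small fraction of the signs. A good approximation to an almost eigenvector of the old signing reveals where the signs were resampled. Hence a positive fraction of the vector cannot be recovered from a sufficiently noisy observation (Proposition 7.3).
3. Take a limiting process that is almost as far from Gaussian as possible. Removing its Gaussian part and renormalizing moves it further away, which is a contradiction.

Several ingredients have precedents. Smoothing by a Gaussian wave is used in [BS], and noise concentrated in a spectral window is used in [DM, HHW]. Bounding a posterior covariance by integrating over the noise level is standard in stochastic localization [EM]. Proposition 4.1 is a limiting form of quantum ergodicity, and its proof uses an orthogonality relation from [BS, Section 4]. Lemma 7.2 is the usual symmetrization estimate for random restrictions of an operator, as in [RV].

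We do not treat the spectral edges. We also do not prove that the variance is $1$ for proper eigenvectors. For almost eigenvectors the range $[0,1]$ cannot be reduced.

**Outline of the paper.** Section 2 states the results for finite graphs, and Section 3 collects preliminaries. Section 4 classifies certain invariant kernels on the tree. Section 5 gives the limiting form of the main theorem, which includes joint Gaussianity. Sections 6, 7 and 8 carry out the three parts above. The Appendix lists the standard facts that we quote.

## 2. The main theorem

Fix $d\ge3$ and put $q=d-1$. The *bulk* is the interval $(-2\sqrt q,2\sqrt q)$. Let $T$ be the $d$-regular tree, with root $o$. For $\lambda$ in the bulk, the *Gaussian wave* $\Psi_\lambda$ is the unique automorphism invariant centered Gaussian process on $T$ that has variance $1$ and satisfies $A_T\Psi_\lambda=\lambda\Psi_\lambda$ [El].

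Let $G$ be a simple $d$-regular graph on $n$ vertices.

- $G$ is *$\delta$-tree-like* if the neighborhood of radius $\lceil1/\delta\rceil$ is a tree for all but $\delta n$ vertices.
- $G$ is a *$\gamma$-expander* if all its adjacency eigenvalues, apart from one copy of $d$, have absolute value at most $d-\gamma$.
- A *coloring* is a function $a:V(G)\to[0,1]$.
- A signing $s:E(G)\to\{\pm1\}$ is *$p$-random* if its values are independent and each takes both signs with probability at least $p$.

Let $A_s$ be the signed adjacency matrix. A *$\delta$-almost eigenvector* with eigenvalue $\lambda$ is a real vector $f$ with $\|f\|^2=n$ and $\|(A_s-\lambda)f\|^2\le\delta^2n$.

To look at $f$ locally, take a uniformly random covering map $\pi:T\to G$. Define $\chi:V(T)\to\{\pm1\}$ by choosing $\chi(o)$ uniformly and requiring $\chi(u)\chi(v)=s(\pi u,\pi v)$ for $u\sim v$. The *lifts* of $f$ and of a coloring $a$ are
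$$\hat f(v)=\chi(v)f(\pi v),\qquad \hat a(v)=a(\pi v).$$
The lift of $A_sf$ is $A_T\hat f$. We write $\mathrm{distr}(f)$ and $\mathrm{distr}(f,a)$ for the laws of $\hat f$ and $(\hat f,\hat a)$. Distances between laws refer to fixed metrizations of the weak topology.

**Theorem 1 (Main theorem).** *For all $p,\gamma,\varepsilon>0$ there is $\delta>0$ with the following property. Let $G$ be a $\delta$-tree-like $\gamma$-expander, let $a$ be a coloring, and let $s$ be a $p$-random signing. With probability at least $1-e^{-\delta n}$, for every $\delta$-almost eigenvector $f$ of $A_s$ with eigenvalue $|\lambda|\le2\sqrt q-\varepsilon$ there is $\sigma\in[0,1]$ such that $\mathrm{distr}(f,a)$ is within $\varepsilon$ of the law of $(\sigma\Psi_\lambda,\hat a)$, where $\Psi_\lambda$ is independent of $\hat a$.*

**Theorem 2 (Graphs without expansion).** *For all $p,\varepsilon>0$ there is $\delta>0$ with the following property. Let $G$ be $\delta$-tree-like and let $s$ be a $p$-random signing. With probability at least $1-e^{-\delta n}$, for every $\delta$-almost eigenvector $f$ with eigenvalue $\varepsilon\le|\lambda|\le2\sqrt q-\varepsilon$, the law $\mathrm{distr}(f)$ is within $\varepsilon$ of the law of $\sigma\Psi_\lambda$. Here $\sigma\geq 0$ is a random variable, independent of $\Psi_\lambda$, with $\mathbb E\sigma^2\le1$.*

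The 2-lift defined by $s$ has vertex set $V(G)\times\{\pm1\}$, and its new eigenvectors are the functions $(x,\pm)\mapsto\pm f(x)$ with $f$ an eigenvector of $A_s$. The pair $(\pi,\chi)$ is a uniformly random covering of this 2-lift by $T$. We obtain the following.

**Corollary 2.1.** *The new bulk almost eigenvectors of a random 2-lift of any tree-like expander are locally Gaussian waves, in the sense of Theorem 1.*

Since $p$ is arbitrary, along any sequence of tree-like expanders we may let $p\to0$ and $\delta\to0$ slowly. Thus $o(n)$ randomly placed negative edges suffice.

The form of the conclusions cannot be improved in general. Signs can be gauged away on a tree, so the constructions in [BS, Section 3] apply and produce every $\sigma\in[0,1]$. Disjoint unions show that $\sigma$ must be random in Theorem 2. On a bipartite graph, an almost eigenvector with eigenvalue $0$ can be supported on one side, so Theorem 2 must exclude $\lambda=0$.

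## 3. Preliminaries

### Invariant processes

The group $\Gamma=\mathrm{Aut}(T)\times\{\pm1\}$ acts on labelings of $T$. The factor $\{\pm1\}$ multiplies lifted vectors, and acts trivially on colorings and on the kernels introduced below. Lifts are $\Gamma$-invariant in law, and so are their weak limits. Let $\mathcal I$ denote the $\sigma$-algebra of $\Gamma$-invariant events. A *cylinder function* is a function of finitely many labels.

Let $P$ be the operator that averages over the Haar measure on the set of elements of $\Gamma$ moving $o$ by distance at most $1$. This set is symmetric, contains the stabilizer of $o$, and generates $\Gamma$. Hence $P$ is a self-adjoint contraction, it does not have the eigenvalue $-1$, and its fixed vectors are the invariant functions. The spectral theorem gives
$$P^\ell\varphi\to\mathbb E(\varphi\mid\mathcal I)\quad\text{in }L^2. \tag{3.1}$$
In particular, the conditional law of a process given $\mathcal I$ does not change when further jointly invariant processes are adjoined. Under $P^\ell$ the root performs $\ell$ steps of a lazy random walk, so its displacement tends to infinity in probability.

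### Spectral windows

The covariance $\omega_\lambda(u,v)$ of $\Psi_\lambda$ depends only on the distance $r$ between $u$ and $v$. It satisfies
$$\omega_\lambda(0)=1,\qquad\omega_\lambda(1)=\lambda/d,\qquad\lambda\omega_\lambda(r)=\omega_\lambda(r-1)+q\,\omega_\lambda(r+1)\quad(r\ge1),$$
and it tends to $0$ as $r\to\infty$. For finitely supported $\xi,\zeta$ put $Q_\lambda(\xi,\zeta)=\sum_{u,v}\xi(u)\omega_\lambda(u,v)\zeta(v)$. If $\varrho$ is the Kesten–McKay density, which is smooth and positive in the bulk, then
$$\langle\xi,\phi(A_T)\zeta\rangle=\int\phi(t)\,Q_t(\xi,\zeta)\varrho(t)\,dt. \tag{3.2}$$
We write $\xi_*=\sum_v\xi(v)\chi(v)\delta_{\pi v}$, so that $\langle\xi,\hat f\rangle=\langle\xi_*,f\rangle$.

From now on, $G_n$ is a sequence of $o(1)$-tree-like graphs, indexed by the number of vertices.

**Lemma 3.1.** *Fix finitely many values $\lambda$ in the bulk and a sequence $\delta_n\to0$. There are numbers $\eta=\eta_n\to0$ with $\delta_n=o(\eta_n)$, and sets $E^\circ\subset E(G_n)$ containing all but $o(n)$ edges, with the following properties. Let $L$ be any fixed positive integer and put $w=L\eta$. Then, uniformly over all signings $s$:*

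*(a) If $\Pi$ is the spectral projection of $A_s$ onto $[\lambda-w,\lambda+w]$, then for all finitely supported $\xi,\zeta$,*
$$w^{-1}\langle\xi_*,\Pi\zeta_*\rangle\to2\varrho(\lambda)Q_\lambda(\xi,\zeta)$$
*in $L^1$ with respect to the random lift.*

*(b) For large $n$ and every $e\in E^\circ$, the $2\times2$ block of $(A_s-\lambda-\mathrm iw)^{-1}$ on $e$ has norm at most $C$ and imaginary part at least $cI$. The constants $c,C>0$ depend only on $d$ and $\lambda$.*

*Proof.* Choose $r_n\to\infty$ so that all but $o(n)$ edges have a tree as their $r_n$-neighborhood, and let $E^\circ$ consist of these edges. Near such an edge, the entries of a fixed polynomial in $A_s$ agree with those on $T$, up to the gauge $\chi$.

First keep $w$ fixed. Approximate the resolvent uniformly on $[-d,d]$ by polynomials. Squeeze the indicator of the window between two polynomials whose difference has small $\varrho$-integral. This handles the case $\xi=\zeta$ of (a), and polarization handles the rest. It follows that, as $n\to\infty$, the quantities in (a) and (b) approach their values on $T$, uniformly in $s$.

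Now let $w\to0$ on $T$. By (3.2), the quantity in (a) has the stated limit. The block in (b) stays bounded, and its imaginary part converges to a positive multiple of the positive definite matrix $\left(\begin{smallmatrix}1&\lambda/d\\ \lambda/d&1\end{smallmatrix}\right)$. A diagonal choice of $\eta_n$, tending to zero slowly enough, finishes the proof. $\square$

## 4. Eigenvector kernels on the tree

The next statement will force posterior covariances to be multiples of $\omega_\lambda$. It is here that the assumption $d\ge3$ is essential.

**Proposition 4.1.** *Let $\lambda_1,\dots,\lambda_k$ be in the bulk. Let $c^{jl}(u,v)$ and $\kappa(u)$ be jointly invariant real processes with $c^{jl}(u,v)=c^{lj}(v,u)$ and $\mathbb E\kappa(o)^2<\infty$. Assume that almost surely*
$$\Big|\sum_vc^{jl}(u,v)\zeta(v)\Big|\le\kappa(u)\,Q_{\lambda_l}(\zeta,\zeta)^{1/2} \tag{4.1}$$
*for all $j,l,u$ and all finitely supported $\zeta$. Put $\beta^{jl}(u)=c^{jl}(u,u)$. Then*
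$$c^{jl}(u,v)=\beta^{jl}(u)\,\omega_{\lambda_l}(u,v).$$
*The function $\beta^{jl}$ takes equal values at vertices at distance $2$. If $\lambda_j+\lambda_l\neq0$, it is constant on $T$.*

*Proof.* Write $c=c^{jl}$ and $\lambda=\lambda_l$. The form $Q_\lambda$ vanishes on $(A_T-\lambda)\delta_v$. So by (4.1), $c(u,\cdot)$ is an eigenfunction with eigenvalue $\lambda_l$. By symmetry, $c(\cdot,v)$ is an eigenfunction with eigenvalue $\lambda_j$.

For a directed edge $e=(v,v')$, let $T_e$ be the component of $T-e$ containing $v$. Let $\mathcal W_e$ be the space of functions with sum zero that are supported on the neighbors of $v'$ other than $v$. On $\mathcal W_e$ we have
$$Q_\lambda(\zeta,\zeta)=(1-\omega_\lambda(2))\|\zeta\|^2,\qquad 0<1-\omega_\lambda(2)\le2.$$

Fix $u$. The spaces $\mathcal W_e$ with $u\in T_e$ are pairwise $Q_\lambda$-orthogonal. Indeed, of two such edges, let $e$ be one that is at least as far from $u$ as the other, $e'$. Then every vertex in the support of $\mathcal W_{e'}$ is equidistant from all vertices in the support of $\mathcal W_e$.

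Let $N_e(u)$ be the Euclidean norm of the functional $\zeta\mapsto\sum_zc(u,z)\zeta(z)$ on $\mathcal W_e$. By (4.1) and Bessel's inequality,
$$\sum_{e:\,u\in T_e}N_e(u)^2\le2\kappa(u)^2.$$
For $e=(v,v')$ and $u\in T_e$, the expectation of $N_e(u)^2$ depends only on the distance $r$ from $u$ to $v$. Given $u$, there are $dq^r$ such edges. Given $e$, there are $q^r$ such vertices. Therefore
$$\mathbb E\sum_{u\in T_e}N_e(u)^2<\infty.$$
So for $\zeta\in\mathcal W_e$, the $\lambda_j$-eigenfunction $g(u)=\sum_zc(u,z)\zeta(z)$ is almost surely square summable on $T_e$.

We claim that $g$ vanishes on $T_e\cup\{v'\}$. Take $u\in T_e$ and let $u'$ be its neighbor in the direction of $v'$. Put $g_{-1}=g(u')$, and let $g_r$ be the average of $g$ over the $q^r$ descendants of $u$ at distance $r$. Then $\lambda_jg_r=g_{r-1}+qg_{r+1}$ for $r\ge0$. Since $|\lambda_j|<2\sqrt q$, the sequence $q^{r/2}g_r$ is a linear combination of $e^{\pm\mathrm i\vartheta r}$ with $0<\vartheta<\pi$. By Cauchy–Schwarz and square summability it tends to zero, so it vanishes identically. This proves the claim.

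Root the tree at any vertex $u$. By the claim, $c(u,\cdot)$ is constant on the children of each vertex other than $u$. It is also constant on any $q\ge2$ neighbors of $u$, and hence on all of them. The eigenvector equation now gives $c(u,v)=\beta(u)\omega_{\lambda_l}(u,v)$ by induction on the distance.

By symmetry, we also have $c(u,v)=\beta(v)\omega_{\lambda_j}(u,v)$. For adjacent $u,v$ this yields
$$\lambda_l\beta(u)=\lambda_j\beta(v),\qquad\lambda_l\beta(v)=\lambda_j\beta(u).$$
If $\lambda_j+\lambda_l\ne0$, then $\beta(u)=\beta(v)$. If $\lambda_j=-\lambda_l\neq0$, then $\beta(u)=-\beta(v)$. If both eigenvalues are zero, compare the two formulas for $c$ at distance $2$ and use $\omega_0(2)=-1/q\ne0$. $\square$

## 5. The limiting form of the main theorem

For the rest of the paper, fix the graphs $G_n$, colorings $a_n$, and values $\lambda_1,\dots,\lambda_k$ in the bulk. We assume:

**(H)** Either all $G_n$ are $\gamma$-expanders for some fixed $\gamma>0$, or $\lambda_j+\lambda_l\ne0$ for all $j,l$, including $j=l$.

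We consider $k$-tuples $f=(f^1,\dots,f^k)$ of vectors, with $\|f\|^2=\sum_j\|f^j\|^2$. Lifts and test vectors $\xi$ have $k$ coordinates as well. The notation $A_s-\lambda$ means that $A_s-\lambda_j$ acts on the $j$-th coordinate.

**Definition 5.1.** Fix $p$-random signings $s_n$ of $G_n$. A process $(F,a)$ on $T$ is *realizable* if, along a subsequence, there are random tuples $f_n$, coupled with $s_n$ in any way, such that
$$\mathbb E\|f_n\|^2\le n,\qquad\mathbb E\|(A_{s_n}-\lambda)f_n\|^2=o(n),$$
and $(\hat f_n,\hat a_n)$ converges in law to $(F,a)$. The law is taken over all sources of randomness.

**Theorem 3 (Limiting form of the main theorem).** *Let $(F,a)$ be realizable. Conditionally on $\mathcal I$, the process $F$ is centered Gaussian and independent of $a$. Its conditional covariance is*
$$\mathbb E\big(F^j(u)F^l(v)\mid\mathcal I\big)=\Sigma_{jl}\,\omega_{\lambda_j}(u,v),$$
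*where $\Sigma$ is $\mathcal I$-measurable, $\mathbb E\operatorname{tr}\Sigma\le1$, and $\Sigma_{jl}=0$ whenever $\lambda_j\ne\lambda_l$.*

The form of the covariance is automatic. By invariance it depends only on the distance, and it satisfies the eigenvector equation in each variable. It therefore equals both $\Sigma_{jl}\omega_{\lambda_j}$ and $\Sigma_{jl}\omega_{\lambda_l}$. Only Gaussianity and independence require proof.

**Proposition 5.2.** *Theorem 3 implies Theorems 1 and 2.*

*Proof.* Suppose that one of the two theorems fails. Then there are $\delta_n\to0$ and $\delta_n$-tree-like graphs $G_n$ on which an offending $\delta_n$-almost eigenvector exists with probability at least $e^{-\delta_nn}$. In the case of Theorem 2 we use constant colorings.

The eigenvalues and the laws $\mathrm{distr}(f,a_n)$ range over a compact set. Passing to a subsequence, we find $\lambda$, a law $\mu$, and sets $\mathcal E_n$ of signings of probability $e^{-o(n)}$, with the following property. Each $s'\in\mathcal E_n$ has an offending vector $f'$ whose eigenvalue is within $o(1)$ of $\lambda$ and whose law $\mathrm{distr}(f',a_n)$ is within $o(1)$ of $\mu$. Assumption (H) holds with $k=1$.

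By the bounded differences inequality, with probability $1-o(1)$ the signing $s_n$ differs from some $s'\in\mathcal E_n$ on $o(n)$ edges. On this event put
$$f_n=\phi_r(A_{s_n})f',\qquad\phi_r(t)=\Big(1-\frac{(t-\lambda)^2}{4d^2}\Big)^r,$$
and otherwise put $f_n=0$. Then $\|f_n\|^2\le n$ and $\|(A_{s_n}-\lambda)f_n\|^2\le Cn/r$. For fixed $r$, the vector $f_n$ agrees with $\phi_r(A_{s'})f'$ outside $o(n)$ vertices, and $\|\phi_r(A_{s'})f'-f'\|=o(\sqrt n)$. Letting $r\to\infty$ slowly shows that $\mu$ is realizable.

By Theorem 3, the first marginal of $\mu$ is a scale mixture of $\Psi_\lambda$. Since $\Psi_\lambda$ depends continuously on $\lambda$, this is a contradiction in the case of Theorem 2.

For Theorem 1 it remains to see that $\mathcal I$ is trivial under $\mu$. Let $\varphi$ be a bounded continuous cylinder function that is invariant under the stabilizer of $o$ in $\Gamma$. For fixed $s'$ and $f'$, its value on the lift depends only on $\pi(o)$. Expansion gives
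$$\mathrm{Var}\,\varphi\le C_\gamma\,\mathbb E(\varphi-\varphi')^2,$$
where $\varphi'$ is the translate of $\varphi$ to a neighbor of $o$. This inequality passes to $\mu$, and then by density to all stabilizer invariant functions in $L^2(\mu)$. Hence invariant functions are constant. So $\mu$ is the law of $(\sigma\Psi_\lambda,a)$ with $\sigma\in[0,1]$ constant and $\Psi_\lambda$ independent of $a$, which is again a contradiction. $\square$

## 6. The posterior mean of an almost eigenvector

In this section the signing $s$ of $G_n$ may have any law. In particular, it may be identically $+1$.

Let $w=L\eta$ be as in Lemma 3.1, and let $\Pi$ project the $j$-th coordinate onto the spectral window $[\lambda_j-w,\lambda_j+w]$ of $A_s$. Let $h$ be a random tuple in the range of $\Pi$, bounded for each $n$, with $\mathbb E\|h\|^2\le n$. For $\tau>0$ define
$$y=h+(\tau w)^{-1/2}\,\Pi g,\qquad m=\mathbb E(h\mid s,y), \tag{6.1}$$
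where $g$ is an independent standard Gaussian vector.

**Theorem 4.** *Assume (H). For every $\tau_0>0$ one can choose $\tau=\tau_n\in[\tau_0/2,\tau_0]$ so that the following holds. Let $(H,M,a)$ be any subsequential limit in law of $(\hat h,\hat m,\hat a_n)$. For every finitely supported $\xi$ there is an $\mathcal I$-measurable $b\ge0$ such that*
$$\mathbb E\big(Be^{\mathrm it\langle\xi,H\rangle}\mid\mathcal I\big)=\mathbb E\big(Be^{\mathrm it\langle\xi,M\rangle}\mid\mathcal I\big)\,e^{-bt^2/2} \tag{6.2}$$
*for all real $t$ and all continuous cylinder functions $B$ of $a$.*

*If $k=1$, then $b=vQ_{\lambda_1}(\xi,\xi)$ for an $\mathcal I$-measurable $v$ with $\mathbb Ev=\lim n^{-1}\mathbb E\|h-m\|^2$.*

Thus for $k=1$ the process $H$ has the law of $M+\sqrt v\,\Psi_{\lambda_1}$, with the wave independent of $(M,v)$.

*Proof.* **Step 1: the noise level.** Let $S=\mathrm{Cov}(h\mid s,y)$, so that $S=\Pi S\Pi$. By (A2) in the Appendix,
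$$\frac d{d\tau}\mathbb E\operatorname{tr}S=-w\,\mathbb E\operatorname{tr}S^2 .$$
Since $0\le\mathbb E\operatorname{tr}S\le n$, we can choose $\tau_n\in[\tau_0/2,\tau_0]$ with
$$w\,\mathbb E\operatorname{tr}S^2\le2n/\tau_0. \tag{6.3}$$

**Step 2: the limiting covariance.** Define
$$c^{jl}(u,v)=\chi(u)\chi(v)\,S\big((\pi u,j),(\pi v,l)\big),\qquad\kappa(u)^2=w\sum_j\|S\delta_{(\pi u,j)}\|^2.$$
By (6.3), $\kappa(o)$ is bounded in $L^2$. For $\zeta$ supported in the $l$-th coordinate, Cauchy–Schwarz gives
$$\Big|\sum_vc^{jl}(u,v)\zeta(v)\Big|\le\kappa(u)\big(w^{-1}\langle\zeta_*,\Pi\zeta_*\rangle\big)^{1/2}. \tag{6.4}$$
By Lemma 3.1(a), the last factor converges in $L^2$ to a constant. Hence the entries of $c$ are uniformly integrable.

Pass to a further subsequence along which $\tau_n\to\tau$ and all these objects converge jointly in law. Let $Y$ be the limit of $\hat y$, and put $Z=Y-M$. By Lemma 3.1(a),
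$$Y=H+\tau^{-1/2}N,$$
where $N$ is independent of $(H,a)$ and is centered Gaussian with covariance form
$$K(\xi,\zeta)=\sum_j2\varrho(\lambda_j)Q_{\lambda_j}(\xi^j,\zeta^j).$$
The same lemma gives $\operatorname{tr}\Pi=O(wn)$, so the entries of $\hat y-\hat m$ are bounded in $L^2$.

In the limit, (6.4) becomes (4.1) with a constant multiple of $\kappa$. Hence $c^{jl}(u,v)=\beta^{jl}(u)\omega_{\lambda_l}(u,v)$ by Proposition 4.1.

We check that each $\beta^{jl}$ is constant on $T$. Under the second alternative of (H), this is part of Proposition 4.1. Under the first, let $x,x',x''$ be consecutive positions of a stationary simple random walk on $G_n$. Every function $\phi$ on $G_n$ satisfies
$$\mathbb E(\phi(x)-\phi(x'))^2\le(d/\gamma)\,\mathbb E(\phi(x)-\phi(x''))^2.$$
Apply this to $\phi(x)=\arctan S((x,j),(x,l))$ and pass to the limit. The right side tends to zero because $\beta^{jl}$ takes equal values at distance $2$. So the left side tends to zero as well.

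Consequently $b_0=\langle\xi,c\xi\rangle$ is an integrable $\mathcal I$-measurable random variable. It is nonnegative because $S$ is positive semidefinite.

**Step 3: integration by parts.** Let $\varphi$ be a bounded continuous cylinder function of $(M,Z,a)$ with bounded continuous derivatives in $M$ and $Z$. At the finite level, evaluate it at $(\hat m,\hat y-\hat m,\hat a_n)$. It is then a function of $s$, $y$ and the lift, and so
$$\mathbb E\big[\langle\xi_*,y-m\rangle\varphi\big]=\mathbb E\big[\langle\xi_*,y-h\rangle\varphi\big].$$
By Gaussian integration by parts, the right side is the expected derivative of $\varphi$ when $y$ moves in the direction $(\tau w)^{-1}\Pi\xi_*$. By (A1), $m$ then moves in the direction $S\xi_*$. Uniform integrability lets us pass to the limit, and we obtain
$$\mathbb E\big[\langle\xi,Z\rangle\varphi\big]=\mathbb E\big[\partial^M_{c\xi}\varphi+\partial^Z_{\tau^{-1}K\xi-c\xi}\varphi\big]. \tag{6.5}$$
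Here $\partial^M$ and $\partial^Z$ denote directional derivatives in the two arguments, and $c$ and $K$ act on $\xi$ as kernels.

**Step 4: conditioning on $\mathcal I$.** Apply (6.5) to $\varphi=\varphi_0\cdot P^\ell\varphi_1$, where $\varphi_1$ is another function of the same kind and
$$\varphi_0=B\exp\big(\mathrm i\alpha\langle\xi,M\rangle+\mathrm i\alpha'\langle\xi,Z\rangle\big).$$
The labelings $c\xi$ and $K\xi$ tend to zero at infinity, and they are bounded by an integrable random variable. The terms in which $P^\ell\varphi_1$ is differentiated therefore vanish as $\ell\to\infty$. Writing $K_0=K(\xi,\xi)$ and using (3.1), we find that
$$\Big(\langle\xi,Z\rangle-\mathrm i\big(\alpha b_0+\alpha'(K_0/\tau-b_0)\big)\Big)\varphi_0$$
has zero expectation against every $\mathbb E(\varphi_1\mid\mathcal I)$. Hence it has zero conditional expectation given $\mathcal I_0$, the invariant $\sigma$-algebra of $(M,Z,a)$.

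Put $b=\mathbb E(b_0\mid\mathcal I_0)$ and $\Phi(\alpha,\alpha')=\mathbb E(\varphi_0\mid\mathcal I)$. By (3.1), $\Phi$ is $\mathcal I_0$-measurable, so $\mathbb E(b_0\varphi_0\mid\mathcal I_0)=b\Phi$. We conclude that
$$\partial_{\alpha'}\Phi=-\big(\alpha b+\alpha'(K_0/\tau-b)\big)\Phi .$$
Integrating from $\alpha'=0$ to $\alpha'=t$, with $\alpha=t$, gives
$$\mathbb E\big(Be^{\mathrm it\langle\xi,Y\rangle}\mid\mathcal I\big)=\mathbb E\big(Be^{\mathrm it\langle\xi,M\rangle}\mid\mathcal I\big)\,e^{-t^2(b+K_0/\tau)/2}. \tag{6.6}$$

On the other hand, $N$ is Gaussian, its correlations tend to zero, and it is independent of $(H,a)$. A second moment computation shows that $P^\ell$ applied to
$$Be^{\mathrm it\langle\xi,H\rangle}\Big(e^{\mathrm it\tau^{-1/2}\langle\xi,N\rangle}-e^{-t^2K_0/(2\tau)}\Big)$$
tends to zero in $L^2$. So the left side of (6.6) also equals $\mathbb E(Be^{\mathrm it\langle\xi,H\rangle}\mid\mathcal I)\,e^{-t^2K_0/(2\tau)}$. This proves (6.2).

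By (6.2), $b$ is the difference of the conditional variances of $\langle\xi,H\rangle$ and $\langle\xi,M\rangle$. It is therefore an invariant function of $(H,M)$.

Finally, if $k=1$, take $v=\mathbb E(\beta^{11}\mid\mathcal I_0)$. Uniform integrability gives $\mathbb Ev=\lim n^{-1}\mathbb E\operatorname{tr}S$, as required. $\square$

## 7. An information inequality for resampled signs

Let $s$ be a $p$-random signing of $G_n$ and let $\lambda$ be in the bulk. Let $f$ be a single random vector with
$$\mathbb E\|f\|^2\le n,\qquad\mathbb E\|(A_s-\lambda)f\|^2\le\delta_n^2n,\qquad\delta_n\to0 .$$
Take $\eta$ and $E^\circ$ from Lemma 3.1.

Independently of $(s,f)$, let $R$ contain each edge of $E^\circ$ independently with probability $\eta$. Redraw the signs on $R$ from their original distributions, and call the result $s'$. An edge is *flipped* if $s'(e)\ne s(e)$. We use two properties of this coupling.

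- The signing $s'$ has the same law as $s$ and is independent of $R$.
- Given $(s,f)$, the edges of $E^\circ$ are flipped independently, with probabilities in $[p\eta,\eta]$.

Fix a positive integer $L$ and put $w=L\eta$. For a signing $\sigma$, write
$$\mathcal G_\sigma=(A_\sigma-\lambda-\mathrm iw)^{-1},\qquad\Theta_\sigma=-\mathrm iw\,\mathcal G_\sigma .$$
Let $|g|_e$ denote the Euclidean norm of $g$ on the two endpoints of $e$. In this section the constants $c,C$ depend only on $d$ and $\lambda$.

**Lemma 7.1.** *We have $\mathbb E\|\Theta_{s'}f-f\|^2\le(C/L+o(1))n$. If $\Pi$ is the spectral projection of $A_{s'}$ onto $[\lambda-w,\lambda+w]$, then also $\mathbb E\|\Pi f-f\|^2\le(C/L+o(1))n$.*

*Proof.* Condition on $(s,f)$ and put
$$\mathcal D(\sigma)=\|\Theta_\sigma f-f\|^2=\Big\langle f,\frac{(A_\sigma-\lambda)^2}{(A_\sigma-\lambda)^2+w^2}f\Big\rangle=\|f\|^2-w\operatorname{Im}f^{\mathsf T}\mathcal G_\sigma f .$$
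Let $\tilde\sigma$ be obtained from $\sigma$ by changing the sign of one edge $e\in E^\circ$. The matrix $V=A_{\tilde\sigma}-A_\sigma$ is supported on $e$ and has norm $2$. The resolvent identity gives
$$\mathcal G_{\tilde\sigma}-\mathcal G_\sigma=-\mathcal G_\sigma(V-V\mathcal G_{\tilde\sigma}V)\mathcal G_\sigma .$$
By Lemma 3.1(b), it follows that $|\mathcal D(\tilde\sigma)-\mathcal D(\sigma)|\le Cw|\mathcal G_\sigma f|_e^2$. For every $\sigma$, the sum of these bounds over $e$ is at most $C\|f\|^2/w$.

Multiply all flip probabilities by $t\in[0,1]$. The derivative in $t$ of the expectation of $\mathcal D$ is then at most $C\eta\|f\|^2/w$. Hence
$$\mathbb E\big(\mathcal D(s')\mid s,f\big)\le\mathcal D(s)+C\|f\|^2/L\le w^{-2}\|(A_s-\lambda)f\|^2+C\|f\|^2/L .$$
The first claim follows because $\delta_n=o(\eta)$. The second follows from $\|\Pi f-f\|^2\le2\mathcal D(s')$. $\square$

The operator that will detect flipped edges is the real symmetric matrix
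$$D=\operatorname{Im}\Theta_{s'}=-\frac{w(A_{s'}-\lambda)}{(A_{s'}-\lambda)^2+w^2}.$$
It depends only on $s'$, and $\|D\|\le1/2$.

**Lemma 7.2.** *Let $\Xi=\sup_{\|g\|\le1}\sum_{e\in R}|Dg|_e$. For large $n$ we have $\mathbb E\,\Xi^2\le CL\eta^2n$.*

*Proof.* Condition on $s'$, and treat the two endpoints of each edge separately. Let $D_e$ be the row of $D$ at one chosen endpoint $x$ of $e\in E^\circ$. By Lemma 3.1(b),
$$\|D_e\|^2\le w\operatorname{Im}\mathcal G_{s'}(x,x)\le Cw .$$
Put $r_e=\mathbf 1_{e\in R}$. Since $\eta\sum_e|\langle D_e,g\rangle|\le C\eta\sqrt n$ for $\|g\|\le1$, it suffices to bound
$$\sup_{\|g\|\le1}\Big|\sum_e(r_e-\eta)\,|\langle D_e,g\rangle|\Big| .$$
Introduce independent uniform signs $\epsilon_e$. By symmetrization and the contraction principle (A5), the second moment of this supremum is at most
$$C\,\mathbb E\Big\|\sum_e\epsilon_er_eD_e\Big\|^2=C\eta\sum_e\|D_e\|^2\le CL\eta^2n .\qquad\square$$

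We write $I(\,\cdot\,;\,\cdot\mid\cdot\,)$ for conditional mutual information.

**Proposition 7.3.** *For every $\theta>0$ there are $v\in(0,1)$ and $\iota>0$, depending only on $\theta,d,\lambda,p$, with the following property. Suppose that $\liminf_n\mathbb P(|f(x)|>\theta)\ge\theta^2$, where $x$ is a uniform vertex. Then, for large $n$, every random vector $m$ with $\mathbb E\|f-m\|^2\le2vn$ satisfies*
$$I(R;m\mid s')\ge\iota\,\eta n .$$

*Proof.* We first choose $L$ large and then $v$ small. Constants $C_\theta$ may also depend on $\theta$, but not on $L$ or $v$.

For $e\in E^\circ$, let $s^e$ be obtained from $s'$ by restoring the sign $s(e)$. Put $g^e=\Theta_{s^e}f-f$. Given $(s,f)$, the vector $g^e$ is independent of whether $e$ is flipped. On the event that $e$ is not flipped, which has probability at least $1/2$, we have $s^e=s'$. So Lemma 7.1 gives
$$\sum_{e\in E^\circ}\mathbb E|g^e|_e^2\le(C/L+o(1))n. \tag{7.1}$$

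If $e$ is flipped, put $V=A_{s'}-A_{s^e}$. On $e$, the matrix $V/2$ is orthogonal. The resolvent identity gives
$$\Theta_{s'}f=(I-\mathcal G_{s'}V)(f+g^e).$$
Restrict this identity to $e$ and take imaginary parts. Since $f$ is real, Lemma 3.1(b) yields
$$|Df|_e\ge c|f|_e-C|g^e|_e. \tag{7.2}$$
Put $t=c\theta/4$, with $c$ as in (7.2).

For large $n$, the expected number of flipped edges with $|f|_e>\theta$ is at least $p\theta^2\eta n/2$. By (7.1) and independence, the expected number of flipped edges with $C|g^e|_e>2t$ is at most $C_\theta(1/L+o(1))\eta n$. If $L$ is large, (7.2) therefore gives
$$\mathbb E\,\#\{e\in R:|Df|_e>2t\}\ge p\theta^2\eta n/4 .$$
By Lemma 7.2 and Cauchy–Schwarz,
$$\mathbb E\,\#\{e\in R:|D(f-m)|_e>t\}\le t^{-1}\,\mathbb E\big(\Xi\,\|f-m\|\big)\le C_\theta\sqrt{Lv}\;\eta n .$$
Consider the set $E_1=\{e\in E^\circ:|Dm|_e>t\}$, which is determined by $(s',m)$. If $v$ is small enough, the last two estimates give
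$$\mathbb E|R\cap E_1|\ge p\theta^2\eta n/8. \tag{7.3}$$

The set $E_1$ is nevertheless small. We have $Df=\operatorname{Im}(\Theta_{s'}f-f)$, so by Lemma 7.1,
$$\mathbb E|E_1|\le dt^{-2}\,\mathbb E\|Dm\|^2\le C_\theta\big(1/L+v+o(1)\big)n\le p\theta^2n/32, \tag{7.4}$$
again for $L$ large and $v$ small.

For a fixed set $E_1$, the unconditional law of $R$ satisfies $\log\mathbb Ee^{|R\cap E_1|}\le2\eta|E_1|$. Apply the entropy inequality (A4) to the conditional law of $R$ given $(s',m)$. Since $R$ is independent of $s'$, (7.3) and (7.4) give
$$I(R;m\mid s')\ge\mathbb E|R\cap E_1|-2\eta\,\mathbb E|E_1|\ge p\theta^2\eta n/16 .\qquad\square$$

## 8. An extremal process and the proof of the main theorem

Fix a nonzero finitely supported $\xi$, and a continuous cylinder function $B$ of the coloring with $1\le B\le2$. For an invariant process $(F,a)$ with finite variance, put
$$W=\langle\xi,F\rangle,\qquad V=\mathbb E(W^2\mid\mathcal I),\qquad\psi_B(t)=\frac{\mathbb E(B\cos tW\mid\mathcal I)}{\mathbb E(B\mid\mathcal I)} .$$
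We write $\psi_1$ for the same function with $B=1$.

Call $t>0$ *admissible* if $8t^2V\le1$. For such $t$, both $\psi_B(2t)$ and $\psi_1(t)$ lie in $[1/2,1]$. Define
$$\Delta(t)=\log\psi_B(2t)-4\log\psi_1(t),\qquad\mathcal N(F)=\mathbb E\sup_{t\text{ admissible}}\frac{|\Delta(t)|}t .$$
The functional $\mathcal N$ measures the failure of Gaussianity and of independence from the coloring.

**Lemma 8.1.** *The following hold.*

*(a) $\mathcal N(rF)=r\mathcal N(F)$ for $r>0$, and $\mathcal N(F)\le8\,\mathbb E|W|$.*

*(b) If $(F,F',a)$ is jointly invariant, then $\mathcal N(F)\le\mathcal N(F')+32\,\|\langle\xi,F-F'\rangle\|_{L^2}$.*

*(c) If $H$ and $M$ are as in Theorem 4, then $\mathcal N(M)\ge\mathcal N(H)$.*

*(d) If $\mathcal N(F)=0$ for all $\xi$ and $B$, then conditionally on $\mathcal I$ the process $F$ is centered Gaussian and independent of $a$.*

*Proof.* We use that the logarithm is $2$-Lipschitz on $[1/2,1]$.

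(a) Homogeneity follows by substitution. Since $1-\cos x\le|x|$, both $\log\psi_B(2t)$ and $4\log\psi_1(t)$ lie between $-8t\,\mathbb E(|W|\mid\mathcal I)$ and $0$.

(b) Work conditionally on $\mathcal I$, and use primes for the quantities attached to $F'$. We may assume $V>0$. Let $r$ be the conditional $L^2$ norm of $W-W'$. If $t$ is admissible for $F$, then
$$t'=\frac{t\sqrt V}{\sqrt V+r}\le t$$
is admissible for $F'$. The conditional $L^2$ norm of $tW-t'W'$ is at most $2tr$. Hence $|\Delta(t)-\Delta'(t')|\le32tr$. Divide by $t$, then take the supremum and the expectation.

(c) By (6.2), the conditional variance of $\langle\xi,M\rangle$ is at most that of $\langle\xi,H\rangle$. So every $t$ admissible for $H$ is admissible for $M$. The Gaussian factors in (6.2) cancel in $\Delta(t)$.

(d) Because $\Gamma$ contains the sign change, $\psi_1$ is the conditional characteristic function of $W$. Likewise, $\psi_B$ is the conditional characteristic function under the measure weighted by $B$. Taking $B=1$ gives, for small $t$,
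$$\log\psi_1(t)=\lim_{r\to\infty}4^r\log\psi_1(2^{-r}t)=-Vt^2/2 .$$
For general $B$ we then get $\psi_B(2t)=\psi_1(t)^4=e^{-2Vt^2}$ for small $t$. A characteristic function that agrees with a Gaussian one near zero is that Gaussian characteristic function. So $W$ has the same centered Gaussian law under all the weighted measures. It remains to let $\xi$ and $B$ range over countable dense families. $\square$

**Proof of Theorem 3.** Fix $\xi$ and $B$, and let $\mathcal N^*$ be the supremum of $\mathcal N$ over all realizable processes. It is finite by Lemma 8.1(a). By Lemma 8.1(d), it suffices to show that $\mathcal N^*=0$.

Suppose that $\mathcal N^*>0$, and put $\theta=\mathcal N^*/(32\|\xi\|_1)$. Let $v$ and $\iota$ be the smallest of the constants that Proposition 7.3 gives for this $\theta$ and for $\lambda_1,\dots,\lambda_k$. These numbers stay fixed for the rest of the proof.

Take a realizable $(F,a)$ with $\mathcal N(F)>\mathcal N^*/2$, realized by tuples $f=f_n$. We may assume that $f$ is bounded for each $n$, by replacing it with zero on an event of probability $o(1)$. By Lemma 8.1(a), some coordinate $j$ has $\mathbb E|F^j(o)|>2\theta$. Since $\mathbb EF^j(o)^2\le1$, Cauchy–Schwarz gives $\mathbb P(|F^j(o)|>\theta)\ge\theta^2$. So Proposition 7.3 applies to $f^j$.

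Construct $R$ and $s'$ as in Section 7. Let $L'$ be a large integer and put $w=L'\eta$. Let $\Pi$ be the corresponding projection for $A_{s'}$, as in Section 6, and set $h=\Pi f$. By Lemma 7.1, for large $n$,
$$\mathbb E\|f-h\|^2\le Cn/L', \tag{8.1}$$
where $C$ does not depend on $L'$ or $F$. Take $L'$ so large that $C/L'\le v$.

Apply Theorem 4 with the signing $s'$ and with $\tau_0=\iota/L'$. Let $y$ and $m$ be as in (6.1). By data processing and the capacity bound (A3),
$$I(R;m\mid s')\le I(h;y\mid s')\le\tfrac12\tau_0wn=\tfrac12\iota\,\eta n .$$
Proposition 7.3 therefore forces $\mathbb E\|f-m\|^2>2vn$.

The vector $f-h$ is orthogonal to the range of $\Pi$, which contains $h-m$. So (8.1) gives $\mathbb E\|h-m\|^2\ge vn$. Since $m$ is a conditional expectation of $h$,
$$\mathbb E\|m\|^2=\mathbb E\|h\|^2-\mathbb E\|h-m\|^2\le(1-v)n. \tag{8.2}$$

Lift $f$, $h$ and $m$ using the signing $s'$, and pass to a joint limit $(F,H,M,a)$. The law of $(F,a)$ is unchanged, because $s$ and $s'$ differ on $o(n)$ edges in expectation.

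We have $\|(A_{s'}-\lambda)m\|\le w\|m\|$ with $w\to0$, and $s'$ has the same law as $s$. Together with (8.2), this shows that $\big((1-v)^{-1/2}M,\,a\big)$ is realizable. Parts (a), (c) and (b) of Lemma 8.1, combined with (8.1), now give
$$\sqrt{1-v}\;\mathcal N^*\ge\mathcal N(M)\ge\mathcal N(H)\ge\mathcal N(F)-32\|\xi\|_1\sqrt{C/L'} .$$
Let $L'\to\infty$, and then let $\mathcal N(F)\to\mathcal N^*$. We obtain $\sqrt{1-v}\,\mathcal N^*\ge\mathcal N^*$, a contradiction.

This proves Theorem 3. By Proposition 5.2, it also proves Theorems 1 and 2. $\square$

## Appendix: Standard facts

Let $h$ be a bounded random vector in a Euclidean space, and let $y=h+t^{-1/2}g$ with $g$ an independent standard Gaussian vector. Put $m=\mathbb E(h\mid y)$ and $S=\mathrm{Cov}(h\mid y)$. In the paper we use the following three facts conditionally on the signing, in the range of $\Pi$, with $t=\tau w$.

**(A1)** The Jacobian of $y\mapsto m$ is $tS$. This is the Hatsell–Nolte identity; see [DPS, Proposition 1].

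**(A2)** We have $\frac d{dt}\mathbb E\operatorname{tr}S=-\mathbb E\operatorname{tr}S^2$; see [EM].

**(A3)** We have $I(h;y)\le\frac t2\,\mathbb E\|h\|^2$. This is the capacity bound for the Gaussian channel [CT].

We also use two general inequalities.

**(A4)** For probability measures $\nu,\nu_0$ and a bounded function $\phi$, the relative entropy of $\nu$ with respect to $\nu_0$ is at least $\int\phi\,d\nu-\log\int e^\phi\,d\nu_0$.

**(A5)** For a bounded set $\mathcal T\subset\mathbb R^N$ and independent uniform signs $\epsilon_i$,
$$\mathbb E\sup_{t\in\mathcal T}\Big|\sum_i\epsilon_i|t_i|\Big|^2\le4\,\mathbb E\sup_{t\in\mathcal T}\Big|\sum_i\epsilon_it_i\Big|^2 .$$
This is a case of the contraction principle [LT, Theorem 4.12].
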